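\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\G}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\g}{\gamma}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HFL}{\mathit{HFL}}
\newcommand{\SFH}{\mathit{SFH}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{A short proof of naturality in Heegaard Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Juh\'asz, Thurston, and Zemke that
strong Heegaard invariants have no monodromy, and deduce that Heegaard Floer,
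link Floer, and sutured Floer homology are natural. We follow Heegaard surfaces,
rather than diagrams, through a 2-parameter family of functions, and so need no
classification of the bifurcations of gradient vector fields. We also show that
handleswap invariance follows from the other axioms, so that no holomorphic
triangles have to be counted to verify it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Heegaard Floer groups of Ozsv\'ath and Szab\'o~\cite{OS04}, and their
versions for links~\cite{OS08} and sutured manifolds~\cite{Ju}, are computed
from a Heegaard diagram. Juh\'asz, Thurston, and Zemke~\cite{JTZ} proved that
the groups computed from different diagrams are canonically isomorphic. This is
what gives a meaning to individual Floer homology classes and to the action of a
diffeomorphism. The purpose of this paper is to prove their result more simply.

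\subsection{Motivation}

Two diagrams of a 3-manifold are related by Heegaard moves, and each move
induces an isomorphism. The problem is to show that every loop of moves induces
the identity. In~\cite{JTZ}, such a loop is filled in by a 2-parameter family of
gradient vector fields. The bifurcations of the family, classified by Palis,
Takens, and Vegter, are translated into loops of overcomplete diagrams, and
these are resolved case by case into elementary loops. One elementary loop, the
simple handleswap, is then treated by a neck-stretching argument for holomorphic
triangles. Recent extensions of the theorem, such as that of Guth and
Manolescu~\cite{GM}, follow the same plan.

Most of these bifurcations move the attaching curves but not the Heegaard
surface. The surface is only affected by births and deaths of index 1--2 pairs,
and by flow lines from index~2 to index~1. We keep track of nothing else. The
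relations that remain both follow from one fact about mapping classes, which we
prove using the lantern relation.

\subsection{Statement of results}

\begin{theorem}[{\cite[Theorems~1.5, 1.8, and~1.9]{JTZ}}]\label{thm:hf}
The groups $\widehat{\HF}$, $\HF^-$, $\HF^+$, and $\HF^\infty$ of based, closed,
connected, oriented 3-manifolds, the groups $\widehat{\HFL}$ and $\HFL^-$ of
based oriented links in $S^3$, and the groups $\SFH$ of balanced sutured
manifolds are the values of functors to $\FF[U]$-modules, where $U$ acts
trivially on the hat and sutured versions. The morphisms in each source category
are the diffeomorphisms preserving the given structure, and isotopic
diffeomorphisms induce the same map.
\end{theorem}

The substance of this is the following result, whose terms are recalled in
Section~\ref{sec:invariants}. For strong Heegaard invariants, it is the main
theorem of Juh\'asz, Thurston, and Zemke~\cite[Theorem~2.38]{JTZ}. Our statement
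is stronger, as it assumes only three of their four axioms.

\begin{theorem}\label{thm:main}
Let $\cS$ be a set of diffeomorphism types of sutured manifolds that contains
the type of $(M,\g)$. Let $F\colon\G(\cS)\to\mathcal C$ be a weak Heegaard
invariant satisfying Functoriality, Commutativity, and Continuity. Then any two
vertices of $\G_{(M,\g)}$ are joined by an oriented path, and
\[
F(\eta)=F(\nu)
\]
whenever $\eta$ and $\nu$ are oriented paths in $\G_{(M,\g)}$ with the same
endpoints. Furthermore, $F$ satisfies handleswap invariance.
\end{theorem}

We take from~\cite{JTZ} the definitions, the idea of filling a loop of diagrams
by a disk of functions, and the formal passage from sutured manifolds to based
manifolds and links. We use none of its lemmas. Apart from textbook Morse theory
and low-dimensional topology, Theorem~\ref{thm:main} rests on two classical
results: the normal forms for 2-parameter families of functions
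(Theorem~\ref{thm:generic}), and Cerf's theorem~\cite{Ce68} that a
diffeomorphism of $D^3$ fixed near the boundary is isotopic to the identity
through such diffeomorphisms. The original proof depends on both as well. For
Theorem~\ref{thm:hf}, we also quote the isomorphisms that Ozsv\'ath and Szab\'o
assign to Heegaard moves.

Several other ideas are borrowed. Abouzaid and Manolescu~\cite{AM} phrase the
axioms in terms of splittings. Laudenbach~\cite{La} proves the
Reidemeister--Singer theorem by reordering 1-parameter families of functions,
and Gay and Kirby~\cite{GK} study the reordering of 2-parameter families.
Eyeglass twists are due to Freedman and Scharlemann~\cite[Sections~2
and~3]{FS}, who showed how to factor them and how to use them to pass between
dual disks. For their expression by Dehn twists and the link with the lantern
relation, see Zupan~\cite{Zu}. Lemma~\ref{lem:same} is close to the observation
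that a handleswap can be moved next to a basepoint, which is credited to Kang
in~\cite{JTZ}; see also Hendricks, Hom, Stoffregen, and
Zemke~\cite[Lemma~11.3]{HHSZ}. To our knowledge, the redundancy of the
handleswap axiom is new.

\subsection{Outline}

In Section~\ref{sec:invariants}, we turn $F$ into an invariant of Heegaard
splittings. In Section~\ref{sec:eyeglass}, we show that eyeglass twists act
trivially, and hence that a stabilization map is determined by either one of its
two curves. Section~\ref{sec:functions} collects the Morse theory. In
Section~\ref{sec:translate}, we define $F$ on Morse functions and transport it
along generic paths, independently of the path. We prove Theorem~\ref{thm:main}
in Section~\ref{sec:proof} and Theorem~\ref{thm:hf} in Section~\ref{sec:hf}.

\section{Heegaard invariants}\label{sec:invariants}

\subsection{Sutured manifolds and diagrams}

A \emph{sutured manifold} $(M,\g)$ is a compact oriented 3-manifold with
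$\partial M=R_-\cup\g\cup R_+$, where $\g=s(\g)\times[-1,1]$ is a union of
annuli running from $R_-$ to $R_+$. As in~\cite{JTZ}, we assume that $M$ has no
closed components and that $\g$ meets each component of $\partial M$. We do not
assume that $M$ is connected or balanced.

An \emph{attaching set} in a compact oriented surface $\Sigma$ is a set of
disjoint simple closed curves all of whose complementary regions meet
$\partial\Sigma$. Attaching 2-handles to $\Sigma\times I$ along it gives a
\emph{compression body}. A \emph{Heegaard surface} is a surface $\Sigma\subset M$
with $\partial\Sigma=s(\g)$ that cuts $M$ into compression bodies $V\supset R_-$
and $W\supset R_+$. Since $W$ is $R_+\times I$ with 1-handles attached, $R_+$ is
$\pi_1$-injective in $W$, and the components of $W$ are handlebodies and hence
irreducible. A \emph{$W$-curve} is a simple closed curve in $\Sigma$ that bounds
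a disk in $W$. The same remarks and terms apply to $V$. We recall a classical
fact; cf.~Bonahon~\cite[Appendix~B]{Bo}.

\begin{lemma}\label{lem:slides}
Any two attaching sets for $W$ are related by isotopies and handleslides, and
every non-separating $W$-curve belongs to one.
\end{lemma}

\begin{proof}
Let $\mathbf D$ be the disks bounded by an attaching set. Cutting $W$ along them
gives $R_+\times I$, and each disk leaves two scars on $R_+\times\{0\}$. If $E$
is a disk disjoint from $\mathbf D$ with $\partial E\subset\Sigma$, then
$\partial E$ bounds a disk $\Delta\subset R_+\times\{0\}$. If $\Delta$ contains
exactly one scar of $D\in\mathbf D$, then $E$ can replace $D$, by sliding $D$
over the other scars in $\Delta$.

Let $\mathbf D'$ be a second system, or a single non-separating disk. Remove the
circles of $\mathbf D\cap\mathbf D'$ by an isotopy. Surgery along an outermost
subdisk of $\mathbf D'$ splits some $D\in\mathbf D$ into two disks, and the
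associated disks $\Delta_1\subset\Delta_2$ differ by one scar of $D$. So one of
the two can replace $D$, which lowers $|\mathbf D\cap\mathbf D'|$. Once the
systems are disjoint, each $E\in\mathbf D'\setminus\mathbf D$ can replace some
disk of $\mathbf D\setminus\mathbf D'$, because the curves $\partial\mathbf D'$
are independent in homology.
\end{proof}

\subsection{Strong Heegaard invariants}

An \emph{isotopy diagram} $H=(\Sigma,[\boldsymbol\alpha],[\boldsymbol\beta])$ is
a surface with two isotopy classes of attaching sets. Those that define a
sutured manifold in $\cS$ are the vertices of a graph $\G(\cS)$ with the
following edges. An \emph{$\alpha$-} or \emph{$\beta$-equivalence} replaces one
attaching set by another for the same compression body. A \emph{diffeomorphism}
is an orientation-preserving diffeomorphism of surfaces that matches the
diagrams. A \emph{stabilization} replaces a disk $D\subset\Sigma$ disjoint from
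the curves by a one-holed torus $T$ carrying a new $\alpha$-curve and a new
$\beta$-curve that meet transversely once. A \emph{destabilization} is the
reverse.

A \emph{weak Heegaard invariant} $F\colon\G(\cS)\to\mathcal C$ assigns objects
of a category $\mathcal C$ to vertices and isomorphisms to edges, and hence to
oriented paths. It is \emph{strong} if it satisfies four axioms.

\smallskip\noindent\textbf{Functoriality.} $F$ is a functor on
$\alpha$-equivalences, on $\beta$-equivalences, and on diffeomorphisms. A
stabilization and its reverse induce inverse maps.

\smallskip\noindent\textbf{Commutativity.} $F$ commutes on each rectangle whose
two pairs of opposite sides are
\begin{enumerate}[label=(C\arabic*)]
\item $\alpha$-equivalences and $\beta$-equivalences;
\item equivalences of one kind and stabilizations;
\item equivalences of one kind and a single diffeomorphism;
\item stabilizations in two disjoint disks;
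\item stabilizations, and diffeomorphisms that match the disks $D$ and the tori
$T$, respectively, and agree outside them.
\end{enumerate}

\noindent\textbf{Continuity.} A diffeomorphism $H\to H$ isotopic to $\Id_\Sigma$
induces the identity.

\smallskip\noindent\textbf{Handleswap invariance.} $F$ commutes on certain
triangles consisting of an $\alpha$-equivalence, a $\beta$-equivalence, and a
diffeomorphism~\cite[Definition~2.31]{JTZ}. We only need to know that the
diffeomorphism is, by its definition, an eyeglass twist in the sense of
Section~\ref{sec:eyeglass}.

\smallskip
The subgraph $\G_{(M,\g)}$ has as vertices the isotopy diagrams of the Heegaard
surfaces in $M$. It contains all edges between them, except that a
diffeomorphism $\Sigma\to\Sigma'$ must be isotopic in $M$, relative to $s(\g)$,
to the inclusion of $\Sigma$.

Until Section~\ref{sec:hf}, we fix an $F$ that satisfies the first three axioms.

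\subsection{From diagrams to splittings}

A \emph{splitting} $S=(\Sigma,V,W)$ is an oriented surface with a compression
body on each side, such that the resulting sutured manifold lies in $\cS$. An
\emph{isomorphism} of splittings is an orientation-preserving diffeomorphism of
surfaces that extends over both sides. We regard Heegaard surfaces as
splittings.

By Functoriality and (C1), the $\alpha$- and $\beta$-equivalences identify the
objects $F(H)$, for all diagrams $H$ of $S$, in a consistent way. We write
$F(S)$ for this one object. By (C3), an isomorphism $d\colon S\to S'$ induces a
map $d_*\colon F(S)\to F(S')$. This is functorial, and by Continuity it depends
only on the isotopy class of $d$.

A $V$-curve and a $W$-curve are \emph{dual} if they meet transversely once. A
regular neighborhood $T$ of their union is a \emph{bubble}. It determines the
two curves up to isotopy. Replacing $T$ by a disk $D$, and cutting $V$ and $W$
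along the disks that the curves bound, gives a splitting $S/T$ of the same
sutured manifold. Every diagram of $S/T$ drawn in the complement of $D$
stabilizes to a diagram of $S$. By (C2), the resulting isomorphism
\[
\sigma_T\colon F(S/T)\to F(S)
\]
does not depend on the diagram. If $d\colon S\to S'$ takes $T$ to $T'$, and
$\bar d\colon S/T\to S'/T'$ agrees with $d$ outside $D$, then (C5) gives
\begin{equation}\label{eq:nat}
d_*\circ\sigma_T=\sigma_{T'}\circ\bar d_* .
\end{equation}
In particular, it does not matter which disk we use to form $S/T$, provided that
we identify two such models by a map that is the identity outside the disks.
Another consequence is that a relation among the maps induced by some
automorphisms can be checked after stabilizing away from their supports.
Finally, (C4) says that the maps $\sigma_T$ for disjoint bubbles can be composed
in any order.

\section{Eyeglass twists and handleswaps}\label{sec:eyeglass}

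We write $\tau_c$ for the right-handed Dehn twist about $c$.

\begin{definition}
An \emph{eyeglass} $(a,b,\lambda)$ in $S$ consists of a $V$-curve $a$, a
disjoint $W$-curve $b$, and an arc $\lambda$ from $a$ to $b$ that is otherwise
disjoint from them. A regular neighborhood of $a\cup\lambda\cup b$ is bounded by
copies of $a$ and $b$ and a third curve $c$. The \emph{eyeglass twist} is
\[
E=\tau_a\tau_b\tau_c^{-1}.
\]
The curve $a$ or $b$ is \emph{primitive} if it has a dual disjoint from the rest
of the eyeglass. The eyeglass and its twist are \emph{simple} if both curves are
primitive, with disjoint duals.
\end{definition}

The map $E$ is an automorphism of $S$. Indeed, $a$ bounds a disk in $V$ and
$b\cup c$ bounds an annulus in $V$, and twisting about these extends $E$ over
$V$. The argument for $W$ is symmetric.

For a simple eyeglass, let $Y$ be a regular neighborhood of the eyeglass and the
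two duals. It consists of two bubbles joined by a band. Up to
orientation-preserving diffeomorphism there is only one such configuration of
four curves and an arc, because the elliptic involution of a bubble exchanges
the two sides of each of its curves.

\begin{lemma}\label{lem:same}
If $E_1$ and $E_2$ are simple eyeglass twists on the same component of $\Sigma$,
then $(E_1)_*=(E_2)_*$.
\end{lemma}

\begin{proof}
First suppose that $Y_1\cap Y_2=\emptyset$. Removing the four bubbles gives a
splitting $\bar S$ in which $Y_i$ has become a disk $D_i$. Let
$\sigma\colon F(\bar S)\to F(S)$ be the composite of the four stabilization
maps. Choose a diffeomorphism $k\colon Y_1\to Y_2$ matching the configurations.
There is a diffeomorphism $\bar d$ of $\bar S$, isotopic to the identity, that
exchanges $D_1$ and $D_2$ and equals $k^{\pm1}$ on their boundaries. Extend it
by $k^{\pm1}$ to a diffeomorphism $d$ of $\Sigma$. This is an automorphism of
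$S$, since it takes a four-fold stabilized diagram of $\bar S$ to another. As
$d$ permutes the bubbles, \eqref{eq:nat} and (C4) give
$d_*\sigma=\sigma\bar d_*=\sigma$. So $d_*=\Id$, and the claim follows from
$dE_1d^{-1}=E_2$.

In general, stabilize twice in a disk outside $Y_1\cup Y_2$. This creates a
third simple eyeglass, to which we can compare each of the first two.
\end{proof}

\begin{lemma}\label{lem:lantern}
After one stabilization away from the eyeglass $(a,b,\lambda)$, its twist is the
product of the twists of two eyeglasses $(a,b_i,\lambda_i)$ in which $b_i$ is
primitive. If $a$ was primitive, then both of these are simple. The same holds
with the roles of $a$ and $b$ reversed.
\end{lemma}

\begin{proof}
Stabilize next to $b$, on the side opposite to $\lambda$. This creates a
$V$-curve $a'$ and a dual $W$-curve $b_1$. Let $b_2$ be the band sum of $b$ and
$b_1$ along a short arc that misses $a'$. Then $b$, $b_1$, and $b_2$ bound a
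pair of pants, which $a'$ crosses in a single arc $\lambda_3$ from $b_1$ to
$b_2$. Let $\lambda_1$ and $\lambda_2$ be disjoint arcs that start on $a$, run
parallel to $\lambda$, and continue through the pair of pants to $b_1$ and $b_2$
without meeting $\lambda_3$. The curve $a'$ shows that $b_i$ is primitive in
$(a,b_i,\lambda_i)$. A dual of $a$ that missed $b\cup\lambda$ misses everything
we have added.

The curves $a$, $b_1$, $b_2$, and $c$ bound a four-holed sphere, in which
$\lambda_1$, $\lambda_2$, and $\lambda_3$ are disjoint arcs joining the first
three in pairs. Let $c_i$ be the third curve of $(a,b_i,\lambda_i)$. After
possibly exchanging the indices $1$ and $2$, the lantern
relation~\cite[Section~5.1]{FM} reads
\[
\tau_{c_1}\tau_{c_2}\tau_b=\tau_a\tau_{b_1}\tau_{b_2}\tau_c .
\]
The twists on the right commute with all the others, so
\[
E_2E_1=\tau_a^2\tau_{b_1}\tau_{b_2}(\tau_{c_1}\tau_{c_2})^{-1}
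=\tau_a\tau_b\tau_c^{-1}=E.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:eyeglass}
Every eyeglass twist $E$ satisfies $E_*=\Id$. In particular, $F$ satisfies
handleswap invariance.
\end{proposition}

\begin{proof}
If $E$ is simple, then after a stabilization it is a product of two simple
twists. By Lemma~\ref{lem:same}, we have $E_*=E_*^2$, and so $E_*=\Id$.
Lemma~\ref{lem:lantern} now gives the claim when one of the two curves is
primitive, and a second application gives it in general.
\end{proof}

Let $a$ be a $V$-curve with a dual $b$, and let $T$ be their bubble. Write
$\Sigma/a$ for $\Sigma\setminus a$ with a point added at each of the two new
ends. This is a model for the surface of $S/T$. Its splitting $S/a$ does not
depend on $b$: we cut $V$ along a disk and attach a 2-handle to $W$. So
$\sigma_T$ is a map $\sigma_{a,b}\colon F(S/a)\to F(S)$.

\begin{proposition}\label{prop:dual}
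The map $\sigma_{a,b}$ does not depend on $b$. We denote it by $\sigma_a$.
Symmetrically, a $W$-curve $b$ that has a dual determines a map
$\sigma_b\colon F(S/b)\to F(S)$.
\end{proposition}

\begin{proof}
Let $b$ and $b'$ be dual to $a$, and first suppose that they are disjoint. In
$\Sigma/a$ they become arcs joining the two added points $e_1$ and $e_2$, and
their union is a circle. A parallel copy $b_0$ of this circle is the band sum of
$b$ and $b'$ along an arc of $a$, so it is a $W$-curve. Join $b_0$ to $a$ by a
short arc arriving at the end $e_2$, and let $E$ be the twist of this eyeglass.
It preserves $a$. The induced map $\bar E$ of $\Sigma/a$ pushes $e_2$ once
around the circle, with a detour around $e_1$, so $\bar E$ is isotopic to the
identity.

After possibly inverting $E$, the point $e_2$ travels back along $b$ and out
along $b'$, so $\bar E$ takes the arc $b$ to the arc $b'$. Hence
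$E(b)=\tau_a^k(b')$ for some $k$, up to an isotopy preserving $a$. Two
$W$-curves have algebraic intersection number zero, so $k=0$. By~\eqref{eq:nat}
and Proposition~\ref{prop:eyeglass},
\[
\sigma_{a,b'}=E_*\circ\sigma_{a,b}\circ\bar E_*^{-1}=\sigma_{a,b}.
\]

In general, let $b$ and $b'$ bound disks $B$ and $B'$ in $W$ that meet in arcs.
These cut off at least two outermost subdisks of $B'$, and one of them misses
$a$. Surgery along it splits $B$ into two disks, one of which has boundary $b''$
dual to $a$. After a small push, $b''$ is disjoint from $b$, and
$|b''\cap b'|<|b\cap b'|$. The claim follows by induction.
\end{proof}

\section{Generic families of functions and their gradients}\label{sec:functions}

Near $\partial M$, fix a function $f_\partial$ without critical points that is
$\pm1$ on $R_\pm$ and is the projection to $[-1,1]$ on $\g$. Also fix a metric
there for which $\nabla f_\partial$ is tangent to $\g$. A \emph{function} will
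be a smooth map $f\colon M\to[-1,1]$ with $f^{-1}(\pm1)=R_\pm$ that equals
$f_\partial$ near $\partial M$. A \emph{metric} will be one that equals the
fixed metric near $\partial M$. Both form convex sets. Flow lines are those of
the upward gradient.

\subsection{Singularities and flow lines}

\begin{theorem}[{\cite[Chapter~I]{Ce70}, \cite[Chapter~I]{HW}}]\label{thm:generic}
Any two Morse functions are joined by a generic path, and every generic loop
extends to a generic family $f_t$, $t\in D^2$. Here \emph{generic} means the
following. Near each degenerate critical point, in suitable parameters and
$t$-dependent coordinates,
\[
f_t=c(t)+u_t(x)\pm y^2\pm z^2,
\]
where $u_t=x^3-t_1x$ (a \emph{birth-death}) or, in 2-parameter families only,
$u_t=\pm(x^4+t_1x^2+t_2x)$ (a \emph{swallowtail}). A generic path has finitely
many birth-deaths, at distinct times. In $D^2$, the non-Morse parameters form a
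finite graph. On its edges, the \emph{walls}, there is one birth-death. At an
interior vertex, either two walls cross and there are two birth-deaths, or two
walls form a cusp and there is one swallowtail.
\end{theorem}

We pay no attention to coincidences of critical values. From now on, all
functions are members of generic families. We use four standard facts about
gradients.

\begin{enumerate}[label=(G\arabic*)]
\item A vector field $v$ is the gradient of $f$ for some metric if this is so
near $\partial M$ and the critical points, and $df(v)>0$ elsewhere.
\item A limit of flow lines, of a convergent sequence of pairs $(f,g)$, is a
broken flow line.
\item For a fixed Morse function and a generic family of metrics, a flow line
from index $i$ to index $j\le i$ occurs in codimension $i-j+1$. Conditions on
distinct flow lines are independent, since the field can be perturbed at a point
of one line without changing the others.
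\item Assign to the critical points of $f$ numbers in $(-1,1)$ that increase
along every flow line between them. Then they are the critical values of a
function $f'$ such that $f'-f$ is locally constant near the critical points and
$df'(\nabla f)>0$ elsewhere.
\end{enumerate}

Fact (G4) is the rearrangement lemma~\cite[Theorem~4.1]{Mi}, whose proof does
not need nondegeneracy. To move $p$ within a slab $f^{-1}[c,c']$ in which no
flow line joins it to another critical point, one replaces $f$ by
$(1-\mu)f+\mu\,(h\circ f)$. Here $\mu$ is constant on flow lines, equals $1$
near those that begin or end at $p$, and is supported close to them, and $h$ is
a diffeomorphism of $[c,c']$ that is the identity near the ends and a
translation near $f(p)$. One first lowers all points in increasing order of
their targets, and then raises them in decreasing order.

\subsection{Good metrics and separating surfaces}

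\begin{definition}
A critical point is \emph{low} if its Hessian has at least two positive
eigenvalues, \emph{high} if it has at least two negative eigenvalues, and
\emph{middle} otherwise. A metric is \emph{good} for $f$ if every flow line
between two critical points begins at a low point or ends at a high point.
\end{definition}

So the middle points are the degenerate ones of the form $u_t(x)-y^2+z^2$. For a
Morse function, a metric is good if and only if no flow line goes from index~2
to index~1. For a good metric, a non-constant broken flow line between critical
points also begins at a low point or ends at a high point.

\begin{lemma}\label{lem:open}
Goodness is an open condition on the pair $(f,g)$, as $f$ varies among Morse
functions or in a generic family. Moreover, near a good pair, no flow line joins
critical points that come from two different middle points.
\end{lemma}

\begin{proof}
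Being low and being high are open conditions. So by (G2) and the preceding
remark, the second claim holds, and a forbidden flow line near a good pair would
have to join two critical points coming from the same middle point. It would go
from a maximum of $u_t$ to a minimum or an inflection point, or from an
inflection point to a minimum. Such points are adjacent critical points of
$u_t$, so the first has the larger value. This is impossible.
\end{proof}

Consider surfaces with boundary $s(\g)$ that cut $M$ into a part below,
containing $R_-$, and a part above, containing $R_+$, and that the flow crosses
transversely upwards. Such a surface is a \emph{lower surface} if the critical
points below it are exactly the low ones, and an \emph{upper surface} if those
above it are exactly the high ones. For a good metric, both exist, as zero sets
of functions given by (G4). Two lower surfaces meet the same flow lines, once
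each, so the flow gives an isotopy from one to the other. The same holds for
upper surfaces.

If $f$ is Morse, the two notions agree, and we speak of a \emph{separating
surface}. This is a Heegaard surface. Indeed, by (G4), the part below is built
from $R_-\times I$ with 0- and 1-handles, and the 0-handles cancel because every
component of $M$ meets $R_-$. The part above is similar.

\begin{lemma}\label{lem:good}
Every function $f$ has a good metric that is Euclidean, near each degenerate
critical point, in the coordinates of Theorem~\ref{thm:generic}. If $f$ is Morse
or lies on a wall, then the space of all good metrics for $f$ is path-connected.
\end{lemma}

\begin{proof}
For metrics that are Euclidean as stated, the flow lines leaving a high point or
entering a low point lie on a curve. Those entering a middle point lie on a
surface, as do those leaving it. So general position removes all forbidden flow
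lines, except those between two middle birth-deaths. For Morse functions,
path-connectedness follows from (G3). It remains to treat two middle
birth-deaths, and functions on a wall.

A birth-death has an arbitrarily small neighborhood $B\cong D^2\times I$, which
we call a \emph{box}, such that a change of $f$ supported in the interior of $B$
turns it into the height function of $B$. To see this, consider
$f=x^3\pm y^2\pm z^2$ on $\R^3$, and let $\bar f=f+\delta x\chi$, where $\chi$
is a cutoff function at the origin and $\delta>0$ is small. Then
$|\nabla\bar f|$ is bounded below, and the distant level sets are planes. So the
normalized gradient flow identifies $\bar f$ with the projection
$\R^2\times\R\to\R$. Take a large $B$, and shrink it by
$(x,y,z)\mapsto(r^2x,r^3y,r^3z)$.

Given disjoint boxes around the birth-deaths, let $\bar f$ be the resulting
Morse function on $M$. There is an isotopy $\psi_r$ of $M$, starting at the
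identity and preserving $\bar f$, that takes each box into itself and ends by
taking it as close to its axis $\{0\}\times I$ as we like. For a good pair, let
$K_+$ be the union of the high points and the flow lines leaving them, and let
$K_-$ be the union of the low points and the flow lines entering them. By (G2),
these sets are compact, as are their unions over a compact family of good
metrics.

Suppose that $f$ has two middle birth-deaths. Choose a metric $g$ that is a
product on the boxes and otherwise generic. It is good for $\bar f$, and the two
axes lie on distinct flow lines outside $K_+\cup K_-$. So no broken flow line
joins the axes. By compactness, for $(\bar f,\psi_1^*g)$ the boxes miss
$K_+\cup K_-$, and no flow line joins them. Any metric that agrees with
$\psi_1^*g$ outside the boxes is then good for $f$.

Suppose that $f$ has one birth-death $p$, and that $g_0$ and $g_1$ are good.
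Write $K$ for $K_+$ if $p$ is low, for $K_-$ if $p$ is high, and for
$K_+\cup K_-$ if $p$ is middle. If $K$ misses a box $B$ for one of $f$ and
$\bar f$, then it is the same set for both, and the metric is good for one if
and only if it is good for the other. Choose $B$ disjoint from $K(g_0)$ and
$K(g_1)$, and deform both metrics linearly near $B$ so that they become the
product metric on $B$. Join them by a generic path $g_s$ of such metrics. Each
$g_s$ is good for $\bar f$, and $K(g_s)$ misses the axis, because the axis lies
on a single flow line and so a collision has codimension~2. For $\bar f$, we
have $K(\psi_r^*g)=\psi_r^{-1}(K(g))$. So $K$ misses $B$ along the three paths
$\psi_r^*g_0$, $\psi_1^*g_s$, and $\psi_r^*g_1$, and together these join $g_0$
to $g_1$ through good metrics for $f$.
\end{proof}

\section{Translating families of functions to Heegaard splittings}
\label{sec:translate}

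\subsection{Codimension-0}

To a Morse function with a good metric, assign $F(\Sigma)$, where $\Sigma$ is a
separating surface. Different choices of $\Sigma$ are identified by the flow,
and $\Sigma$ remains separating for nearby pairs. So we get a local system on
the space of such pairs. Transport along a path is the map induced by an isotopy
through separating surfaces.

\begin{proposition}\label{prop:codim0}
For a fixed Morse function $f$, this local system has no monodromy on the space
of good metrics.
\end{proposition}

\begin{proof}
Fill a loop of good metrics by a generic disk $g_t$. By (G3), the flow lines
from index~2 to index~1 in this family are isolated. None of them occurs at the
same parameter as a second one, or as a flow line between points of equal index.
In particular, no properly broken flow line goes from index~2 to index~1, so by
(G2) there are finitely many bad parameters. It suffices to consider a small
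circle around one of them, $t_0$.

Let the bad flow line go from $q$ to $p$. By (G4), there is a rearrangement $f'$
with $f'(q)<0<f'(p)$ that puts all other low points below $q$ and all other high
points above $p$. The gradients for $t$ near $t_0$ still increase $f'$. The
surface $L=(f')^{-1}(0)$ meets the two flow lines leaving $q$ in points
$x_1(t),x_2(t)$, and the two entering $p$ in points $y_1(t),y_2(t)$. The only
coincidence among these is $x_1(t_0)=y_1(t_0)$. For $t\ne t_0$, we get a
separating surface $\Sigma_t$ from $L$ by adding a thin tube along the arc from
$y_1$ through $p$ to $y_2$, and one along the arc from $x_1$ through $q$ to
$x_2$. The meridians of these tubes are a $V$-curve $a$ and a $W$-curve $b$.

The monodromy of $\Sigma_t$ around the circle is given by the framed braid that
the four feet trace out in $L$. The two arcs vary smoothly over the whole disk
bounded by the circle, so we can frame them over this disk, and then no foot
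rotates. The feet $x_2$ and $y_2$ contribute nothing. The feet $x_1$ and $y_1$
stay in a small disk $\Delta\subset L$, where they wind around each other some
number $k$ of times. Now $\tau_{\partial\Delta}$ winds them around each other
once and also rotates each of them once. So the monodromy is
$(\tau_a\tau_b\tau_{\partial\Delta}^{-1})^{\pm k}$, which acts trivially by
Proposition~\ref{prop:eyeglass}.
\end{proof}

By Lemma~\ref{lem:good} and Proposition~\ref{prop:codim0}, the objects assigned
to the good metrics for $f$ are canonically identified with one object $F(f)$. A
path of good metrics remains good for nearby functions, so the objects $F(f)$
form a local system on the space of Morse functions.

\subsection{Codimension-1}

Let $f_t$ be a generic family, and let $t_0$ lie on a wall, with birth-death
$p$. Choose metrics $g_t$ for $t$ near $t_0$ with $g_{t_0}$ good, and a lower
surface $\Sigma^-$ at $t_0$. For Morse parameters $t$ near $t_0$, we define
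\[
\kappa_t\colon F(\Sigma^-)\to F(f_t).
\]
If $p$ is not middle, or if $t$ is on the side of the wall where $p$ disappears,
then $\Sigma^-$ is separating for $(f_t,g_t)$, and $\kappa_t$ is the identity.
Otherwise, $p$ splits into points $p_1$ and $p_2$ of index~1 and~2, and $p_1$ is
the only low point above $\Sigma^-$. We get a separating surface $\Sigma_t$ by
adding to $\Sigma^-$ a tube along the descending arc of $p_1$. The flow lines
leaving $p_1$ meet $\Sigma_t$ in a $V$-curve $a$, those entering $p_2$ meet it
in a $W$-curve $b$, and the flow identifies $\Sigma_t/a$ with $\Sigma^-$. We set
$\kappa_t=\sigma_a$. For $t$ and $t'$ on opposite sides of the wall, the
\emph{wall-crossing map} is $\kappa_{t'}\circ\kappa_t^{-1}$.

\begin{lemma}\label{lem:wall}
The curve $a$ has a dual, so $\kappa_t$ is defined. The wall-crossing map is
independent of the choices, and commutes with transport along the wall. It is
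unchanged if we use an upper surface and $\sigma_b$ in place of $\Sigma^-$ and
$\sigma_a$.
\end{lemma}

\begin{proof}
First suppose that $p$ is middle and that $g_t$ is Euclidean near $p$, so that
the gradient is $(u_t'(x),-2y,2z)$. As $f_t(p_2)-f_t(p_1)$ is small, a flow line
from $p_1$ to $p_2$ stays in the chart. So there is exactly one, along which the
planes $y=0$ and $z=0$ meet transversely. Thus $b$ is dual to $a$.

By Lemma~\ref{lem:good}, any two choices of metrics are joined by a path of
choices. Along this path, for $t$ close enough to $t_0$, the pair $(\Sigma_t,a)$
and the identification of $\Sigma_t/a$ with $\Sigma^-$ change by isotopies. They
also change by isotopies when we replace $\Sigma^-$ using the flow, or move $t$
on one side of the wall. So $a$ always has a dual, and by~\eqref{eq:nat} the map
$\sigma_a$ commutes with transport. This proves the first two claims.

For the last claim, we may assume that $p$ is middle and that $g_t$ is Euclidean
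near $p$. Let $\Sigma^+$ be an upper surface at $t_0$. The flow lines entering
$p$ meet $\Sigma^-$ in a compact arc; let $D$ be a disk neighborhood of it. For
all $t$ near $t_0$, the flow gives an embedding
$\phi_t\colon\Sigma^-\setminus D\to\Sigma^+$. On the side where $p$ disappears,
$\phi_t$ is the restriction of the map by which we identify the separating
surfaces $\Sigma^-$ and $\Sigma^+$. On the other side, the part of $\Sigma_t$
not reached from $\Sigma^-\setminus D$ is a bubble $T$ containing $a\cup b$.
Then $\sigma_a$ and $\sigma_b$ are both $\sigma_T$, for the two models
$\Sigma^-$ and $\Sigma^+$ of $\Sigma_t/T$, and these models are identified by an
extension of $\phi_t$ over $D$. Since $\phi_t$ is continuous in $t$, and
extensions over a disk are unique up to isotopy, the two identifications
$\Sigma^-\to\Sigma^+$ are isotopic.
\end{proof}

\subsection{Codimension-2}

By composing transport and wall-crossing maps, we obtain from each generic path
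between Morse functions $f$ and $f'$ an isomorphism $F(f)\to F(f')$.

\begin{proposition}\label{prop:codim2}
This isomorphism does not depend on the path.
\end{proposition}

\begin{proof}
Fill a generic loop by a generic disk. By Lemma~\ref{lem:wall}, it suffices to
consider a small circle around a vertex $t_0$ of the graph of walls. By the last
claim of that lemma, we are free to replace $f_t$ by $-f_t$ and exchange the
roles of $V$ and $W$. So we may assume that a middle swallowtail has $u=-x^4$.

Choose metrics $g_t$ that are good at $t_0$ and Euclidean near the degenerate
points, and a lower surface $\Sigma^-$ at $t_0$. By Lemma~\ref{lem:open}, these
metrics are good for all $t$ near $t_0$, so we can use them to compute each
wall-crossing map. In every chamber at $t_0$ we define a map
$\kappa_t\colon F(\Sigma^-)\to F(f_t)$ that commutes with transport, in such a
way that each wall-crossing map is $\kappa_{t'}\circ\kappa_t^{-1}$. The
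composite around the circle is then the identity.

\emph{No middle point.} The surface $\Sigma^-$ is a lower surface for all $t$,
and $\kappa_t=\Id$.

\emph{One middle point, a birth-death.} Define $\kappa_t$ as for its wall alone.
On the other wall, the birth-death is low or high, so the surfaces $\Sigma^-$
and $\Sigma_t$ and the curve $a$ persist across it.

\emph{Two middle birth-deaths.} By Lemma~\ref{lem:open}, no flow line joins the
two pairs of critical points that are born. So, in the chamber where both pairs
exist, they give two disjoint bubbles in $\Sigma_t$, with $V$-curves $a$ and
$a'$. The flow identifies the surfaces in the other three chambers with
$\Sigma_t/a$, $\Sigma_t/a'$, and $(\Sigma_t/a)/a'=\Sigma^-$. The wall-crossing
maps are the four maps $\sigma_a$ and $\sigma_{a'}$ between these. By (C4), the
two composites $F(\Sigma^-)\to F(\Sigma_t)$ agree, so $\kappa_t$ can be defined
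as required.

\emph{A middle swallowtail.} Outside the cusp, the swallowtail gives one point
of index~2, so $\Sigma^-$ is separating and we set $\kappa_t=\Id$. Inside the
cusp, it gives two points of index~2 and one of index~1. The latter determines a
curve $a\subset\Sigma_t$ with $\Sigma_t/a=\Sigma^-$, and we set
$\kappa_t=\sigma_a$. On both walls, $\Sigma^-$ is a lower surface and this same
point of index~1 is born. The two walls provide different duals of $a$, but by
Proposition~\ref{prop:dual} both wall-crossing maps are $\sigma_a$.
\end{proof}

\section{Strong Heegaard invariants have no monodromy}\label{sec:proof}

It remains to realize the edges of $\G_{(M,\g)}$ by paths of functions. Call a
Heegaard surface \emph{standard} if it agrees with $f_\partial^{-1}(0)$ near
$\partial M$. A Morse function $f$ is \emph{adapted} to a standard surface
$\Sigma$ if $f^{-1}(0)=\Sigma$ is a regular level, all critical points in $V$
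have index~1, and all those in $W$ have index~2. Then every metric is good and
$\Sigma$ is separating, so $F(f)=F(\Sigma)$.

\begin{lemma}\label{lem:adapted}
The functions adapted to $\Sigma$ form a non-empty path-connected space.
\end{lemma}

\begin{proof}
The handle decomposition given by a diagram provides one such function. Let
$f_0$ and $f_1$ be two. By uniqueness of collars, we may assume that they agree
near $\Sigma$. We deform $f_0$ to $f_1$ on $W$; the argument on $V$ is the same.

Choose generic metrics for $f_0$ and $f_1$ that agree near $\Sigma$ and are
Euclidean in Morse charts. The descending disks give attaching sets
$\boldsymbol\beta_0$ and $\boldsymbol\beta_1$. An isotopy of
$\boldsymbol\beta_0$ is realized by changing the gradient between two regular
levels~\cite[Lemma~4.7]{Mi}. A handleslide is realized by placing one critical
point above another and pushing its descending circle across an ascending flow
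line of the other. So by Lemma~\ref{lem:slides} we may assume that
$\boldsymbol\beta_0=\boldsymbol\beta_1$. By (G4) and uniqueness of tubular
neighborhoods, we may also assume that all critical values in $W$ are $1/2$ and
that the attaching maps $S^1\times D^1\to\Sigma$ agree. Matching the Morse
charts and extending along flow lines, as in~\cite[Theorem~3.13]{Mi}, gives a
diffeomorphism $\psi$ of $W$ that is the identity near $\Sigma\cup\g$ and
satisfies $f_1\circ\psi=f_0$.

Every path in $W$ with ends on $\g$ is homotopic, relative to its ends, into
$\Sigma\cup\g$, and $R_+$ is $\pi_1$-injective. So $\psi|_{R_+}$ fixes the
homotopy class of every arc, and is therefore isotopic to the identity relative
to $\partial R_+$. Using this isotopy level by level in a collar of $R_+$, we
make $\psi$ the identity near all of $\partial W$, keeping $f_1\circ\psi=f_0$.
The components of $W$ are handlebodies. By irreducibility, $\psi$ is isotopic,
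relative to $\partial W$, to a map that is the identity near a system of
meridian disks. By Cerf's theorem on the complementary balls, it is isotopic to
the identity. Composing $f_1$ with this isotopy gives the required path.
\end{proof}

A \emph{tubing} of a Heegaard surface $\Sigma$ is a surface $\Sigma'$ obtained
by adding a thin tube along an arc in $W$ that cobounds a disk in $W$ with an
arc in $\Sigma$. The meridian $a$ of the tube has a dual, and $\Sigma'/a=\Sigma$,
so a tubing induces a map $\sigma_a\colon F(\Sigma)\to F(\Sigma')$.

\begin{lemma}\label{lem:tubing}
A stabilization in $\G_{(M,\g)}$ induces the same map as an isotopy followed by
a tubing. Of two tubings on the same component of $\Sigma$, the second induces
the same map as the first followed by an isotopy.
\end{lemma}

\begin{proof}
Let $\Sigma\setminus D=\Sigma'\setminus T$ be a stabilization. Compressing
$\Sigma'$ along the $V$-curve of $T$ gives a Heegaard surface
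$(\Sigma\setminus D)\cup D'$ of which $\Sigma'$ is a tubing. Cutting $M$ along
$\Sigma\setminus D$ gives $V\cup_DW$, which is a union of handlebodies and hence
irreducible. In it, the disks $D$ and $D'$ have the same boundary, so they are
isotopic relative to the boundary. The first claim follows from~\eqref{eq:nat}.

For the second, the two disks that define the tubings are related by an ambient
isotopy that preserves $\Sigma$. Its final map takes one tubed surface to the
other, and the induced map of $\Sigma$ is isotopic to the identity. Now
apply~\eqref{eq:nat} again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Handleswap invariance was shown in Proposition~\ref{prop:eyeglass}. For standard
surfaces $\Sigma$ and $\Sigma'$, choose adapted functions and a generic path
between them, and let
\[
\Phi_{\Sigma,\Sigma'}\colon F(\Sigma)\to F(\Sigma')
\]
be the resulting isomorphism. By Proposition~\ref{prop:codim2} and
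Lemma~\ref{lem:adapted}, it is independent of the choices, and
$\Phi_{\Sigma',\Sigma''}\circ\Phi_{\Sigma,\Sigma'}=\Phi_{\Sigma,\Sigma''}$. We
show that every edge of $\G_{(M,\g)}$ induces $\Phi$. For $\alpha$- and
$\beta$-equivalences, this is the definition of $F(\Sigma)$.

Let $d\colon\Sigma\to\Sigma'$ be given by an isotopy. By uniqueness of collars
and isotopy extension, we may assume, without changing the isotopy class of $d$,
that it comes from an ambient isotopy $\phi_s$ fixed near $\partial M$. If $f$
is adapted to $\Sigma$, then $f\circ\phi_s^{-1}$ is adapted to $\phi_s(\Sigma)$,
and transport along this path is $d_*$. So $d_*=\Phi_{\Sigma,\Sigma'}$. Every
Heegaard surface is isotopic to a standard one, so $\Phi$ extends uniquely to
all Heegaard surfaces in such a way that every isotopy induces $\Phi$.

Next, take $f$ adapted to $\Sigma$, and create a pair of critical points of
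index~1 and~2 just above a given component of $\Sigma$. At the moment of birth,
$\Sigma$ is a lower surface, so the wall-crossing map is that of a tubing of
this component. Then use (G4) to lower the new point of index~1 below level~$0$,
keeping the vector field. This ends at an adapted function, and changes the
separating surface by an isotopy. So one tubing of each component of $\Sigma$
induces $\Phi$. By Lemma~\ref{lem:tubing}, so does every tubing, and hence every
stabilization and destabilization.

Thus any oriented path from a diagram on $\Sigma$ to a diagram on $\Sigma'$
induces $\Phi_{\Sigma,\Sigma'}$. Such a path exists, because along a generic
path of functions the separating surface changes by isotopies, tubings, and
their inverses, and a tubing is a stabilization for a suitable choice of
diagrams.
\end{proof}

\section{Heegaard Floer homology}\label{sec:hf}

Let $\HF$ be any of the theories in Theorem~\ref{thm:hf}, with basepoints
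regarded as boundary components of $\Sigma$. We quote two facts about a fixed
Heegaard surface and a single stabilization. They are due to Ozsv\'ath and
Szab\'o~\cite[Section~2.5]{OS06}, and hold with the same proofs for links and
sutured manifolds, using the maps of~\cite{OS08,Ju,GW}. A uniform exposition can
be found in~\cite[Section~9.1]{JTZ}.

\begin{enumerate}[label=(F\arabic*)]
\item The continuation and triangle maps form a transitive system of
isomorphisms between the groups $\HF$ computed from all admissible diagrams of a
given splitting and all regular almost complex structures.
\item A stabilization induces an isomorphism that commutes with those of (F1).
\end{enumerate}

These maps respect $\mathrm{Spin}^c$ structures, and admissibility is understood
one $\mathrm{Spin}^c$ structure at a time where necessary. A diffeomorphism acts
by transporting all the data. So $\HF$ is a weak Heegaard invariant that
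satisfies Functoriality, (C1), (C2), (C3), and (C5). Two checks remain.

\begin{lemma}\label{lem:continuity}
$\HF$ satisfies Continuity.
\end{lemma}

\begin{proof}
A diffeomorphism isotopic to $\Id_\Sigma$ is a product of final maps of
isotopies $d_s$, each supported in a small disk or half-disk. Consider one such
isotopy, and choose an admissible diagram whose curves miss its support. If $J$
is regular, then so is each $J_s=(d_s)_*J$. The map $(d_1)_*$ is the identity on
generators, from the complex for $J_0$ to that for $J_1$, followed by the
continuation map back to $J_0$. For the constant path at $J_s$, the only
solutions of index zero are the constant strips, and these are regular. By
Gromov compactness and admissibility, the continuation map between $J_s$ and any
nearby $J_{s'}$ is therefore the identity on generators. Subdividing $[0,1]$
gives $(d_1)_*=\Id$.
\end{proof}

A direct proof of (C4) would have to compare two orders of stretching necks. We
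can avoid this by algebra.

\begin{lemma}\label{lem:c4}
$\HF$ satisfies \textup{(C4)}.
\end{lemma}

\begin{proof}
Stabilizations on different components of $\Sigma$ act on different factors of a
tensor product, so we consider a single component.

The group $A=\prod_{\mathfrak s}\Aut\HF(S,\mathfrak s)$, where $\mathfrak s$
runs over $\mathrm{Spin}^c$ structures, is residually finite. Indeed,
$\HF^+(S,\mathfrak s)$ is the union of the finite submodules $\ker U^k$. In the
other cases, $N=\HF(S,\mathfrak s)$ is finitely generated over a polynomial or
Laurent polynomial ring over $\FF$, so its elements are separated by the finite
quotients $N/IN$, for ideals $I$ of finite index. Every automorphism acts on
these finite submodules or quotients.

In Section~\ref{sec:eyeglass}, we used (C4) only to prove Lemma~\ref{lem:same}
for disjoint $Y_1$ and $Y_2$. Here is another proof of that case. Let $\rho$ be
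a homomorphism from $A$ to a finite group $G$. Stabilize further, in some fixed
order, to obtain disjoint configurations $Y_1,\dots,Y_n$ with $n>|G|$, and use
the stabilization maps to identify the Floer groups. The twists $E_i$ extend to
diffeomorphisms of the sutured manifold supported in balls, so $(E_i)_*\in A$.
Then $\rho((E_i)_*)=\rho((E_j)_*)$ for some $i\ne j$. By permuting the disks
$D_1,\dots,D_n$ inside a larger disk, as in Lemma~\ref{lem:same}, we get an
automorphism $d$ that conjugates $E_i$ to $E_1$ and $E_j$ to $E_2$. It too
extends with support in a ball, so $d_*\in A$. Hence
$\rho((E_1)_*)=\rho((E_2)_*)$. As $\rho$ was arbitrary, $(E_1)_*=(E_2)_*$. So
Propositions~\ref{prop:eyeglass} and~\ref{prop:dual} hold for $\HF$.

Now let $(a_1,b_1)$ and $(a_2,b_2)$ be the dual pairs of two disjoint bubbles.
Let $b$ be a band sum of $b_1$ and $b_2$ along an arc that misses $a_1\cup a_2$,
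and let $Y$ be a regular neighborhood of the bubbles and the arc. For the bubble
$T$ of each of the pairs
\[
(a_1,b_1),\quad(a_1,b),\quad(a_2,b),\quad(a_2,b_2),
\]
consider the one-holed torus $Y/T$ in $S/T$. Consecutive pairs share a curve. If
we take surgery along this curve as the model for both, then $S/T$ and $Y/T$ are
the same for the two pairs, and so is $\sigma_T$ by
Proposition~\ref{prop:dual}. All the models agree outside $Y$. So $Y/T$ is a
bubble in all four cases, and by~\eqref{eq:nat} the map
$\sigma_T\circ\sigma_{Y/T}$ is the same in all four. The first and the last of
these maps are the two composites in (C4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hf}]
By Lemmas~\ref{lem:continuity} and~\ref{lem:c4}, Theorem~\ref{thm:main} applies
to $\HF$. So the groups of the embedded diagrams of $(M,\g)$ form a transitive
system, and we let $\HF(M,\g)$ be its colimit. A diffeomorphism $\phi$ of
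sutured manifolds takes paths of diagrams to paths of diagrams. By
Functoriality, (C3), and (C5), the maps $(\phi|_\Sigma)_*$ commute with those of
all edges, so they define a map of colimits, functorially in $\phi$. If $\phi$
is isotopic to the identity, then $\phi|_\Sigma$ is, up to isotopy, an edge of
$\G_{(M,\g)}$, so this map is the identity.

A based 3-manifold gives a sutured manifold once we choose an oriented 2-plane
at the basepoint. A based link gives one once we choose a second basepoint on
each component. A path of such choices gives a diffeomorphism of sutured
manifolds by isotopy extension. The space of choices is a 2-sphere or a product
of intervals, and so is simply connected. Hence the isotopy class of this
diffeomorphism depends only on the endpoints of the path. The groups for the
different choices therefore form a transitive system, and its colimit is the
required functor.
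\end{proof}

\end{document}
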